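\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theoremz}{Theorem}
\newtheorem{corollaryz}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\YY}{\mathcal Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\db}{\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the contraction theorem for complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact analytic subset of a complex space is a fibre of a proper holomorphic map, defined on a neighbourhood, as soon as it is cut out by formal functions. The formal map need not be a modification, nor flat. In the smooth case the proof is a deformation argument for the Koszul complex, and the singular case is reduced to the smooth one. We deduce an existence theorem for contractions of arbitrary type, a blowing-down criterion for semiample conormal sheaves, the stability of contractions under deformation, and a holomorphic Weinstein theorem for Lagrangian flag manifolds.
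\end{abstract}

\maketitle

\section*{Introduction}

The contraction problem asks when a compact analytic subset $X$ of a complex space $Y$ is a fibre of a proper holomorphic map defined near $X$. It goes back to Grauert's work on exceptional sets \cite{Gra}. Artin \cite{Art2} and, in the analytic category, Bingener \cite{Bin} showed that for \emph{modifications} the problem is formal: a contraction exists if it exists on the formal neighbourhood of the whole exceptional set. Their theorems do not apply to maps which lower the dimension. Nor do they apply when one knows the formal neighbourhood of a single fibre only, and has yet to find out what else will be contracted (see subsection \ref{existing}).

The aim of this paper is to remove both restrictions. Recall that a formal function along $X$ is a compatible sequence of functions on the infinitesimal neighbourhoods of $X$. Our main result is the following.

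\begin{theoremz}\label{main}
Let $X$ be a compact analytic subset of a complex space $Y$. If $X$ is cut out by finitely many formal functions, then there is a proper holomorphic map $g$ from a neighbourhood of $X$ to a ball in some $\C^m$, with $g^{-1}(0)=X$. Moreover, every formal function along $X$ is approximated to any finite order by functions holomorphic near $X$.
\end{theoremz}

The hypothesis is clearly necessary. The space $Y$ may be singular and non-reduced, and no K\"ahler or projectivity condition is imposed. There is also a version for families of fibres (see Definition \ref{def-extends}).

\begin{theoremz}\label{global}
Let $A\subset Y$ be a closed analytic subset and $p:A\to B$ a proper surjective holomorphic map with connected fibres. If $p$ extends formally, then there are a neighbourhood $U$ of $A$ and a proper holomorphic map $\varphi:U\to S$, with $\varphi_*\OO_U=\OO_S$, such that every fibre of $p$ is a fibre of $\varphi$.
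\end{theoremz}

A first consequence is that ampleness can be weakened to semiampleness in Fujiki's criterion \cite{Fuj} for the existence of $\varphi$.

\begin{corollaryz}\label{cor1}
Let $A\subset Y$ be a closed complex subspace with ideal $J$, and $p:A\to B$ a proper surjective holomorphic map with connected fibres. Assume that
\begin{enumerate}
\item[(a)] $p^*p_*(J^d/J^{d+1})\to J^d/J^{d+1}$ is onto for some $d\geq1$;
\item[(b)] $R^1p_*(J^k/J^{k+1})=0$ for all $k\geq 1$.
\end{enumerate}
Then the conclusion of Theorem \ref{global} holds.
\end{corollaryz}

Next, contractions with vanishing first direct image survive in flat families, with no assumption of strong pseudoconvexity.

\begin{corollaryz}\label{cor2}
Let $\YY\to T$ be a flat holomorphic map with fibre $Y$ over $0\in T$. Let $g:Y\to S$ be proper, $X=g^{-1}(s)$, and assume $(R^1g_*\OO_Y)_s=0$. Then $X$ is a fibre of a proper holomorphic map defined on a neighbourhood of $X$ in $\YY$, and every function holomorphic near $X$ in $Y$ extends to a neighbourhood of $X$ in $\YY$.
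\end{corollaryz}

Finally, we extend a theorem of Amerik and Verbitsky \cite{AV} from projective spaces to all flag manifolds.

\begin{corollaryz}\label{cor3}
Let $X$ be a complex Lagrangian submanifold of a holomorphic symplectic manifold. If $X$ is rational homogeneous, then a neighbourhood of $X$ is holomorphically symplectomorphic to a neighbourhood of the zero section of $T^*X$, by a map which is the identity on $X$.
\end{corollaryz}

\section{A more detailed introduction}

\subsection{\underline{Notations; formal functions}}
Complex spaces are Hausdorff and second countable. For a compact set $X\subset Y$ and a sheaf $F$ on $Y$, we write $H^q(X,F)$ for the cohomology of the topological restriction of $F$ to $X$. Thus $H^0(X,\OO_Y)$ is the ring of germs of holomorphic functions along $X$.

\begin{definition}\label{def-cut}
Let $A\subset Y$ be a closed analytic subset with radical ideal $I$, and let $A'$ be open in $A$.
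\begin{itemize}
\item A \textbf{formal function} along $A'$ is an element of $\varprojlim_kH^0(A',\OO_Y/I^{k+1})$. A \textbf{representative of order $k$} is a local holomorphic function which induces its $k$-th term.
\item Formal functions $f=(f_1,\dots,f_m)$ \textbf{cut out} $A'$ if they vanish on $A'$ and if, near each point of $A'$ and for some $c\geq1$, their representatives of order $c$ generate an ideal containing $I^c$.
\end{itemize}
\end{definition}

\begin{remark}\label{rem-cut}
By Nakayama's lemma, the last condition does not depend on the representatives, and it persists when $c$ is increased. Along a compact set we may therefore use a single $c$. If $\pi:Y'\to Y$ is proper and $f$ cuts out a compact set $X$, then $\pi^*f$ cuts out $\pi^{-1}(X)$, by the Nullstellensatz.
\end{remark}

\subsection{\underline{Fibres and contractions}}

\begin{definition}
A compact analytic subset $X\subset Y$ is a \textbf{fibre} in $Y$ if it is the zero set of a holomorphic map $g$ from a neighbourhood of $X$ to some $\C^m$.
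\end{definition}

Such a $g$ becomes proper after shrinking. Indeed, take a small relatively compact neighbourhood $U$ of $X$ and $r>0$ with $|g|>r$ on $\partial U$. Then $g$ maps $U\cap\{|g|<r\}$ properly to the ball of radius $r$. So the first part of Theorem \ref{main} says that $X$ is a fibre.

\begin{definition}\label{def-extends}
A map $p:A\to B$ as in Theorem \ref{global} \textbf{extends formally} if each fibre $X$ of $p$ has an open neighbourhood $A'$ in $A$, and finite systems $f$, $h$ of formal functions along $A'$, such that $f$ cuts out $A'$ and $h|_{A'}$ has zero set $X$.
\end{definition}

This holds whenever $p$ underlies an adic morphism from the completion of $Y$ along $A$ to a formal complex space, for instance a formal modification. One pulls back local generators of an ideal of definition, and local equations of a point. In particular, the hypothesis of Theorem \ref{global} is necessary.

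\begin{example}
Let $X$ be a smooth rational curve in a manifold, with normal bundle $\bigoplus\OO(-a_i)$, $a_i\geq0$. By Corollary \ref{cor1}, $X$ is a fibre. Which nearby curves are contracted with it, and whether the contraction is a modification, depends in general on the higher order neighbourhoods of $X$.
\end{example}

\begin{example}
In Corollary \ref{cor1} one cannot replace (a) by nefness. An elliptic curve on a surface, with normal bundle of degree zero and infinite order, satisfies (b), but all formal functions along it are constant.
\end{example}

\begin{example}\label{ex-div}
The approximation in Theorem \ref{main} fails if the formal functions do not cut out $X$. Choose $\lambda$ on the unit circle, not a root of unity, with $|\lambda^n-1|<n^{-2n}$ for infinitely many $n$. Put $u(x)=\sum_{n\geq1}x^n/n^n$. Let $Y$ be the quotient of $\C^*\times\C^2$ by the skew product
\[(z,x,y)\mapsto(2z,\lambda x,y+u(x)),\]
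and let $X$ be the elliptic curve $x=y=0$. The solution $v\in x\C[[x]]$ of $v(\lambda x)-v(x)=u(x)$ diverges. Expanding in $z$, one sees that the formal functions along $X$ are the power series in $y-v(x)$. If a non-constant one converged, then so would a Weierstrass polynomial $(y-v(x))^k$, hence also $v$. So all functions holomorphic near $X$ are constant.
\end{example}

\subsection{\underline{Quoted results}}
We use the standard theory of coherent sheaves, normalization and Stein factorization \cite{GR}, resolution of singularities near a compact set \cite{BM}, and Whitney's extension theorem and the \L ojasiewicz inequality \cite{Mal}. We also use the next two theorems.

\begin{theorem}[Artin \cite{Art1}]\label{artin}
Let $\Phi(t,x)$ be a finite system of convergent power series, and $x(t)$ a formal solution of $\Phi(t,x(t))=0$ with $x(0)=0$. For each $k$ there is a convergent solution congruent to $x(t)$ modulo $(t)^k$.
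\end{theorem}

\begin{theorem}[Grauert; see {\cite[Ch.~III]{BS}}]\label{grauert}
Let $X$ be a fibre in $Y$, with ideal $I$ and defining map $g$. Let $\C\{t\}$ act through $t=g$. For every coherent sheaf $F$, the $\C\{t\}$-module $H^q(X,F)$ is finite, and its completion is $\varprojlim_kH^q(X,F/I^kF)$.
\end{theorem}

With $q=0$ and $F=\OO_Y$, this shows that the second assertion of Theorem \ref{main} follows from the first.

\subsection{\underline{Existing results}}\label{existing}
The earlier results known to us fall into three groups.
\begin{itemize}
\item \emph{Negativity.} Grauert \cite{Gra} contracted compact subspaces with negative normal bundle. Nakano \cite{Nak} and Fujiki \cite{Fuj} gave relative versions. Fujiki assumes that $A$ is a Cartier divisor, that $J/J^2$ is $p$-ample, and that (b) holds.
\item \emph{Formal modifications.} Artin \cite{Art2} proved that a formal modification of an algebraic space comes from an actual one. For complex spaces, after work of Krasnov \cite{Kra} and Ancona--Tomassini \cite{AT}, this is Bingener's theorem \cite{Bin}, the closest predecessor of our results.
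\item \emph{Fibrations.} If the formal map is flat, then it is a formal family of compact subspaces of $Y$, and Theorem \ref{artin} can be applied in the Douady space \cite{Dou}. Related results, for submanifolds with unitary flat normal bundle, are due to Ueda \cite{Ued}, Koike \cite{Koi} and Gong--Stolovitch \cite{GS}. When the monodromy is infinite, they produce foliations under small divisor conditions.
\end{itemize}
In the first two groups the resulting map is an isomorphism outside the given set. In the third, the fibres or leaves have constant dimension. Theorems \ref{main} and \ref{global} need neither property, and to our knowledge they are new even for smooth $Y$.

The zero section of the cotangent bundle of the Grassmannian $\mathrm{Gr}(2,4)$ shows the difference. It is a fibre of the moment map, and arbitrarily close to it there are fibres which are points and fibres of intermediate dimension. This is the situation behind Corollary \ref{cor3}. In \cite{AV} the Lagrangian is assumed to be contractible by a map which is an isomorphism elsewhere, and this forces it to be a projective space. For strongly pseudoconvex $Y$, Corollary \ref{cor2} goes back to Riemenschneider \cite{Rie}.

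\subsection{\underline{This paper}}
The three remaining sections treat the following points.
\begin{itemize}
\item The smooth case. The fibres of a map $f$ may jump, but the Koszul complexes of $f-t$ always form a family with parameter $t$. We show that their deformation theory is finite dimensional, and we apply Artin's theorem to it.
\item The passage to singular spaces. Normalization and nilpotents both lead to equalizers of homomorphisms of analytic algebras, and one lemma deals with both.
\item The gluing of local contractions, and the corollaries.
\end{itemize}

\section{The smooth case; deforming the Koszul complex}

In this section we prove:

\begin{theorem}\label{smooth}
Let $Y$ be a complex manifold. If a compact analytic subset $X\subset Y$ is cut out by formal functions $\hat f=(\hat f_1,\dots,\hat f_m)$, then $X$ is a fibre.
\end{theorem}

We discard the components of $Y$ which lie in $X$, and we shrink $Y$ around $X$ when needed.

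\subsection{\underline{Smooth equations for $X$}}
A smooth form is called \textbf{flat} if its Taylor series vanishes at every point of $X$.

\begin{lemma}\label{whitney}
After shrinking $Y$, there is a smooth map $f:Y\to\C^m$ such that $f^{-1}(0)=X$, $\db f$ is flat, and the quotient of any flat form by $|f|^2$ is smooth and flat.
\end{lemma}

\begin{proof}
At each point of $X$, $\hat f$ defines a Taylor series. Up to order $k$, these are locally the Taylor series of a representative $f^{(k)}$ of order $k$. By Whitney's theorem they are the Taylor series of a smooth map $f$. They involve only the holomorphic variables, so $\db f$ is flat.

Work near a point of $X$. Let $\rho$ be the distance to $X$ and let $\gamma$ be a system of generators of $I$. The \L ojasiewicz inequality gives $|\gamma|\geq C\rho^\nu$ for some integer $\nu\geq1$. For $k\geq c$, with $c$ as in Definition \ref{def-cut}, it follows that $|f^{(k)}|\geq C_k\rho^{c\nu}$ with $C_k>0$. On the other hand, $f-f^{(k)}=O(\rho^{k+1})$. Taking $k=c\nu$, we get $|f|\geq C'\rho^{c\nu}$ near $X$. Since all derivatives of a flat form are $O(\rho^l)$ for every $l$, the lemma follows.
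\end{proof}

\subsection{\underline{The formal family}}
Let $E$ be the exterior algebra on generators $e_1,\dots,e_m$ of degree $-1$, and put $\iota_j=\partial/\partial e_j$. We work in the graded commutative algebra $(\Omega^{0,\bullet}(Y)\otimes E)[[t]]$, where $t=(t_1,\dots,t_m)$. It carries the derivations $\db$ and
\[\delta=\sum_j(f_j-t_j)\iota_j,\]
both of degree $1$. On $Y\setminus X$, the element
\begin{equation}\label{kappa}
\kappa=\frac{\sum_j\bar f_je_j}{|f|^2-\sum_j\bar f_jt_j},
\end{equation}
expanded as a power series in $t$, satisfies $\delta\kappa=1$. By Lemma \ref{whitney}, multiplication by $\kappa$ preserves the series with flat coefficients. If such a series $c$ satisfies $\delta c=0$, then $c=\delta(\kappa c)$.

\begin{lemma}\label{family}
There are series $w_1,\dots,w_m$ with flat coefficients, of total degree $0$ and with all terms of positive form degree, such that the derivation
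\[D_t=\db+\delta+\sum_jw_j\iota_j\]
satisfies $D_t^2=0$.
\end{lemma}

\begin{proof}
Let $F^q$ denote the series of form degree at least $q$. For any choice of the $w_j$, the derivation $D_t^2$ vanishes on forms, and
\[D_t^2e_j=\db f_j+D_tw_j\]
has flat coefficients. For $w=0$ it lies in $F^1$.

Assume that $D_t^2e_j\in F^q$ for all $j$, where $q\geq1$. Let $c_j$ be its component of form degree $q$. Since $w_j\in F^1$,
\[D_t(D_t^2e_j)=D_t^2(f_j-t_j+w_j)=D_t^2w_j\in F^{q+1}.\]
The component of form degree $q$ of the left side is $\delta c_j$, so $\delta c_j=0$. Replace each $w_j$ by $w_j-\kappa c_j$. Modulo $F^{q+1}$, this changes $D_t^2e_j$ by $-\delta(\kappa c_j)=-c_j$. So now $D_t^2e_j\in F^{q+1}$. The process stops when $q$ exceeds $\dim Y$.
\end{proof}

The graded algebra $\Omega^{0,\bullet}(Y)\otimes\operatorname{End}E$ acts on $\Omega^{0,\bullet}(Y)\otimes E$. We give it the differential $d=[D_0,\cdot\,]$. Thus $d=\db+[b,\cdot\,]$, where $b=D_0-\db$ is a smooth element of degree $1$. The series $a(t)=D_t-D_0$ has no constant term, and Lemma \ref{family} says that
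\begin{equation}\label{MC}
da+a^2=0.
\end{equation}

\subsection{\underline{A homotopy operator}}
Fix an open set $U$ with $X\subset U\Subset Y$. Let $\CC$ be the Banach algebra of $\operatorname{End}E$-valued $(0,\bullet)$-forms of class $C^1$ on $U$, bounded together with their first derivatives. Put
\[\BB=\{x\in\CC:\ dx\in\CC\},\qquad\|x\|_\BB=\|x\|_\CC+\|dx\|_\CC .\]
This is a graded Banach algebra on which $d$ is a bounded differential. It contains the restrictions of smooth forms on $Y$, and in particular the coefficients of $a(t)$.

Although $U$ is not compact, $\BB$ has a Hodge decomposition. The reason is that the Koszul complex is exact away from $X$.

\begin{proposition}\label{hodge}
There are bounded operators $P$ and $G$ on $\BB$, of degrees $0$ and $-1$, such that $P$ is a projection of finite rank and
\[dG+Gd=1-P,\qquad dP=Pd=0,\qquad GdG=G.\]
\end{proposition}

\begin{proof}
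We first construct a homotopy away from $X$. Let $k_0$ be multiplication by the element (\ref{kappa}) at $t=0$. On $Y\setminus X$ we have $dk_0=1+n$, where $n$ has positive form degree, hence is nilpotent, and $dn=0$. So $k_1=k_0(1+n)^{-1}$ satisfies $dk_1=1$. Choose $\theta\in C_c^\infty(U)$ equal to $1$ near $X$, and put
\[k=(1-\theta)k_1,\qquad e=1-dk.\]
Both are smooth on $Y$. The element $e$ is closed, of degree $0$, with compact support in $U$.

Near the support of $e$ we use the Bochner--Martinelli--Koppelman operator $T$ (see \cite[Ch.~IV]{Ran}). It is a convolution with a locally integrable kernel, and
\[\alpha=\db T\alpha+T\db\alpha\]
for compactly supported $(0,\bullet)$-forms $\alpha$ of class $C^1$ on a coordinate space. Choose finitely many charts in $U$, and smooth functions $\chi_i,\chi_i'$ compactly supported in them, with $\chi_i'=1$ on $\operatorname{supp}\chi_i$ and $\sum\chi_i=1$ on $\operatorname{supp}e$. Put $Q=\sum\chi_i'T\chi_i$. For $x\in\BB$ we find $(dQ+Qd)x=\sum\chi_ix+Kx$, where
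\[Kx=\sum_i\bigl(\db\chi_i'\wedge T(\chi_ix)-\chi_i'T(\db\chi_i\wedge x)\bigr)+[b,Qx]+Q[b,x].\]
The operators $Q$ and $K$ are compact on $\CC$. Indeed, $T$ commutes with derivatives, and on bounded sets its kernel is an $L^1$-limit of smooth kernels.

Now put $hx=kx+Q(ex)$ and $Rx=-K(ex)$. For $x\in\BB$,
\[(dh+hd)x=(1-e)x+(dQ+Qd)(ex)=x-Rx.\]
This identity shows that $h$ is a bounded operator on $\BB$, and then that $R$ preserves $\BB$ and commutes with $d$. Being compact on $\CC$ and commuting with $d$, $R$ is compact on $\BB$.

By Riesz--Schauder theory, $\BB$ is the direct sum of the kernel and the image of $(1-R)^N$ for large $N$. Both are closed subcomplexes, the first is finite dimensional, and $1-R$ is invertible on the second. If $\pi$ is the projection to the second, then $(1-R)^{-1}\pi h$ is a contracting homotopy for it. On the first we choose any Hodge decomposition. Together these give a bounded $h'$ and a projection $P$ of finite rank, with $dh'+h'd=1-P$ and $dP=Pd=0$. Then $dh'd=d$, and $G=h'dh'$ has the required properties.
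\end{proof}

\subsection{\underline{From formal to convergent deformations}}
Write $\mm=(t_1,\dots,t_m)$.

\begin{proposition}\label{approx}
There is a holomorphic map $a'$ from a neighbourhood of $0\in\C^m$ to $\BB^1$ which solves (\ref{MC}) and satisfies $a'\equiv a$ modulo $\mm^2$.
\end{proposition}

\begin{proof}
The group $1+\mm\BB^0[[t]]$ acts on the formal solutions of (\ref{MC}) by
\[u\cdot y=uyu^{-1}-(du)u^{-1}.\]
Suppose that $y$ has no constant term and $Gy\equiv0$ modulo $\mm^j$, with $j\geq1$. For $u=1+Gy$ we have $u\cdot y\equiv y-dGy$ modulo $\mm^{j+1}$. Since $GdG=G$, we get $G(u\cdot y)\equiv0$ modulo $\mm^{j+1}$. Iterating, we find $u$ such that $y=u\cdot a$ satisfies $Gy=0$. Then
\[y+G(y^2)=y-Gdy=Py=:x(t)\]
is a formal series with values in the finite dimensional space $H=P\BB^1$.

The map $z\mapsto z+G(z^2)$ has a holomorphic inverse $\beta$ near $0\in\BB^1$, and $y=\beta(x(t))$ as formal series. Consider the holomorphic germ
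\[\Phi:H\to P\BB^2,\qquad\Phi(x)=P(\beta(x)^2).\]
We have $\Phi(x(t))=-Pdy=0$. By Theorem \ref{artin} there is a convergent $x'(t)$ with $\Phi(x'(t))=0$ and $x'\equiv x$ modulo $\mm^2$. Put $y'=\beta(x'(t))$ and $F=dy'+y'^2$. As $dx'=0$, we have $dy'=-dG(y'^2)$. Therefore
\[F=P(y'^2)+Gd(y'^2)=G(Fy'-y'F).\]
For small $t$ the norm of $y'$ is small, so $F=0$. Finally, let $u_1$ be the Taylor polynomial of $u$ of order one. Then $a'=u_1^{-1}\cdot y'$ is the required solution.
\end{proof}

\subsection{\underline{End of the proof of Theorem \ref{smooth}}}
Put $b'=b+a'(t)$. Since $D_0^2=0$, equation (\ref{MC}) for $a'$ reads $\db b'+b'^2=0$. Let $b_q'$ be the component of $b'$ of form degree $q$. It has degree $1-q$ as an endomorphism of $E$. In form degree one the equation is
\begin{equation}\label{degone}
\db b_0'+b_0'b_1'+b_1'b_0'=0.
\end{equation}
Define $\sigma=(\sigma_1,\dots,\sigma_m)$ by $\sigma_j=b_0'(e_j)\in E^0=\C$. It is a function of $(t,y)$, for small $t$ and $y\in U$, of class $C^1$ and holomorphic in $t$. The component of $D_t$ of form degree zero is $\delta$, so
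\begin{equation}\label{sigma}
\sigma(t,y)=f(y)-t+O(|t|^2),
\end{equation}
uniformly in $y$. Apply (\ref{degone}) to $e_j$. Since $b_1'$ preserves $E^{-1}$ and $E^0$, we obtain
\begin{equation}\label{ideal}
\db_y\sigma_j=\sum_i\alpha_{ji}\,\sigma_i
\end{equation}
for some continuous $(0,1)$-forms $\alpha_{ji}$.

By (\ref{sigma}) and the Cauchy estimates, for $r$ small and $|f(y)|<r/2$ the map $t\mapsto t+\sigma(t,y)$ is a contraction of the ball $|t|\leq r$. So $\sigma(t,y)=0$ has a unique solution $t=g(y)$ in this ball, $\partial_t\sigma$ is invertible there, and $g$ is of class $C^1$. Apply $\db$ to the identity $\sigma(g(y),y)=0$. By (\ref{ideal}), what remains is $\partial_t\sigma\cdot\db g=0$. Hence $g$ is holomorphic. Moreover $g(y)=0$ if and only if $\sigma(0,y)=f(y)=0$, that is, if and only if $y\in X$. \qed

\subsection{\underline{Some remarks on the proof}}
The operators $D_t$ are flat superconnections in the sense of Block \cite{Blo}, the Dolbeault version of the twisted complexes of Toledo and Tong \cite{TT}. Proposition \ref{approx} is Kuranishi's construction, in the form given by Goldman and Millson \cite{GM}. Combining versal families with Artin's theorem is also a known device, see for instance Wavrik \cite{Wav}. Parametrized Koszul complexes were used by Levy \cite{Lev} to reprove the direct image theorem for a given proper map. Here they serve to construct the map.

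Note that the deformed operator $D_0+a'(t)$ need not be a derivation, so we leave the class of Koszul complexes. This does no harm, because the graph of $g$ is read off from the last differential alone.

\section{Singular spaces; the end of the proof of Theorem \ref{main}}

By an \textbf{analytic algebra} we mean here a finite product of local algebras of the form $\C\{x\}/\mathfrak a$. Completions are taken with respect to the Jacobson radical. An \textbf{ideal of definition} is an ideal of finite codimension contained in the radical.

\subsection{\underline{On the functions along a fibre}}
Let $X$ be a fibre in $Y$, with proper defining map $g$, and let $\varphi:U\to S$ be the Stein factorization of $g$. The ring $R=H^0(X,\OO_Y)$ is the analytic algebra of $S$ at the finite set $\varphi(X)$. The components of $g$ generate an ideal of definition of $R$. By Theorem \ref{grauert}, $\wh R$ is the ring of formal functions along $X$. Clearly, any system of elements of $R$ which generates an ideal of definition has zero set $X$ near $X$. We also need a converse for formal functions.

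\begin{lemma}\label{defideal}
If $X$ is a fibre and $f\in\wh R^m$ cuts out $X$, then $f$ generates an ideal of definition of $\wh R$.
\end{lemma}

\begin{proof}
The $f_j$ vanish on $X$, so they lie in the radical. Suppose that $\wh R/(f)$ has positive Krull dimension. Then there is a non-constant formal arc $\gamma:\wh R\to\C[[s]]$ with $\gamma(f)=0$. The vector $\gamma(g)$ vanishes to a finite order $e\geq1$.

Take $c$ as in Definition \ref{def-cut}, and $f'\in R^m$ congruent to $f$ modulo $(g)^{c+1}\wh R$. Then $f'$ is a representative of order $c$. Hence $|g|^c\leq C|f'|$ near $X$, and so also on $S$ near $\varphi(X)$. By Theorem \ref{artin} there is a convergent arc in $S$ congruent to $\gamma$ modulo $s^{(c+1)e}$. Along it, $g$ vanishes to order exactly $e$, and $f'$ to order at least $(c+1)e$. This contradicts the inequality.
\end{proof}

\subsection{\underline{On equalizers}}
The next lemma is a finite analogue of Theorem \ref{smooth}. Again we deform the equations of the graph of $f$. The reduction to finitely many unknown series in $t$ is done by Weierstrass division, as in \cite{Art1}.

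\begin{lemma}\label{equalizer}
Let $a,b:R\to R'$ be $\C$-algebra homomorphisms of analytic algebras, and let $f\in\wh R^m$ satisfy $a(f)=b(f)$. Assume that $f$ and $a(f)$ generate ideals of definition of $\wh R$ and $\wh{R'}$. Then there is $g\in R^m$ with $a(g)=b(g)$ and $(g)\wh R=(f)\wh R$.
\end{lemma}

\begin{proof}
Write each local factor of $R$ as $R_i=\C\{x\}/\mathfrak a_i$, and lift $f$ to $F_i\in\C[[x]]^m$. Let $K_i\subset\C[[t,x]]$ be the ideal generated by $F_i-t$ and $\mathfrak a_i$. The quotient by $K_i$ is $\wh R_i$, which is finite over $\C[[t]]$. So, for each variable $x_l$, the ideal $K_i$ contains a distinguished polynomial in $x_l$ with coefficients in $\C[[t]]$. Divide $F_i-t$ successively by the squares of these polynomials. The remainder $G_i(t,x)$ is polynomial in $x$, and $G_i\equiv F_i-t$ modulo $K_i^2$. Therefore
\begin{equation}\label{Gi}
(G_i)+(\mathfrak a_i)=K_i,\qquad G_i(0,0)=0,\qquad\partial_tG_i(0,0)=-\mathrm{Id},
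\end{equation}
the first equality by Nakayama's lemma.

Now consider a local factor $\C\{y\}/(h)$ of $R'$. On it, $a$ is induced by a convergent substitution $x=\alpha(y)$ from some $R_i$, and $b$ by a substitution $x=\beta(y)$ from some $R_{i'}$. Since $a(f)=b(f)$, we have the equality of ideals
\[L:=(F_i(\alpha(y))-t,\,h)=(F_{i'}(\beta(y))-t,\,h)\subset\C[[t,y]].\]
By (\ref{Gi}), $L$ is generated by the column $H=(G_i(t,\alpha(y)),h(y))$, and it contains the components of $G_{i'}(t,\beta(y))$. The quotient by $L$ is finite over $\C[[t]]$. So $L$ contains distinguished polynomials $P_l(t,y_l)$, one for each variable $y_l$. Hence the column $W=(G_{i'}(t,\beta(y)),(P_l)_l)$ satisfies
\begin{equation}\label{system}
W\equiv MH\quad\text{modulo the ideal generated by the }P_l^2,
\end{equation}
for some matrix $M$. After division by the $P_l^2$, we may take $M$ polynomial in $y$.

Regard the coefficients of all the polynomials $G_i$, $P_l$ (other than the leading ones) and $M$, for all local factors, as unknowns. They are finitely many power series in $t$. Condition (\ref{system}) says that the remainder of $W-MH$, on division by the $P_l^2$, is zero. Apply Weierstrass division with the unknowns as independent variables, centred at their values for $t=0$. It shows that the coefficients of this remainder are convergent series in the unknowns. By uniqueness of the remainder, this computation commutes with formal and with convergent substitutions. Theorem \ref{artin} therefore gives convergent $G_i'$, $P_l'$, $M'$ which satisfy (\ref{system}) and agree with the given ones modulo $(t)^2$.

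In $\C\{t,y\}$ we now have $(P')\subset(H')+(P')^2$. So $(P')\subset(H')$ by Nakayama's lemma, and then (\ref{system}) gives
\begin{equation}\label{member}
G_{i'}'(t,\beta(y))\in\bigl(G_i'(t,\alpha(y)),\,h(y)\bigr).
\end{equation}
By (\ref{Gi}) and the implicit function theorem, $(G_i')=(F_i'(x)-t)$ for some convergent $F_i'$ with $F_i'(0)=0$. Substituting $t=F_i'(\alpha(y))$ in (\ref{member}), we get $F_{i'}'\circ\beta\equiv F_i'\circ\alpha$ modulo $(h)$. So the $F_i'$ define $g\in R^m$ with $a(g)=b(g)$. Finally, setting $t=0$ gives $(F_i')=(G_i'(0,x))=(G_i(0,x))$. By (\ref{Gi}), this is the ideal $(F_i)$ modulo $\mathfrak a_i$.
\end{proof}

\subsection{\underline{End of the proof of Theorem \ref{main}}}
Let $f$ cut out $X$. After shrinking, $Y$ has finite dimension and its nilradical $\mathcal N$ is nilpotent. We argue by induction on $\dim Y$, starting with the empty space. The reduction below is the usual one, through the conductor and through square-zero extensions. Remark \ref{rem-cut} will be used throughout.

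\medskip\noindent\emph{The reduced case.}
Let $\nu:Y_1\to Y$ be the normalization and $\pi:\widetilde Y\to Y_1$ a resolution of singularities. By Theorem \ref{smooth}, the preimage of $X$ is a fibre in $\widetilde Y$. Since $\pi_*\OO_{\widetilde Y}=\OO_{Y_1}$, its equations descend. So $X_1=\nu^{-1}(X)$ is a fibre in $Y_1$.

Let $C\subset Y$ and $C_1\subset Y_1$ be the subspaces defined by the conductor. Their dimension is smaller than that of $Y$. By induction, $X\cap C$ is a fibre in $C$ and $X_1\cap C_1$ is a fibre in $C_1$. Thus
\[R=H^0(X_1,\OO_{Y_1})\times H^0(X\cap C,\OO_C),\qquad R'=H^0(X_1\cap C_1,\OO_{C_1})\]
are analytic algebras. Let $a,b:R\to R'$ be the pull-backs from the first and from the second factor. The sheaf $\OO_Y$ is the fibre product of $\nu_*\OO_{Y_1}$ and $\OO_C$ over $\nu_*\OO_{C_1}$. Hence $H^0(X,\OO_Y)$ is the equalizer of $a$ and $b$.

The pull-backs of $f$ define an element of $\wh R^m$ on which $a$ and $b$ agree. By Lemma \ref{defideal}, it satisfies the hypotheses of Lemma \ref{equalizer}. We obtain $g\in H^0(X,\OO_Y)^m$ generating an ideal of definition of $R$. Then $g\circ\nu$ has zero set $X_1$ near $X_1$, so $g$ has zero set $X$ near $X$.

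\medskip\noindent\emph{The non-reduced case.}
We use a second induction, on the least $r$ with $\mathcal N^r=0$. For $r\geq2$ put $J=\mathcal N^{r-1}$, and let $Y'$ be the subspace defined by $J$. Then $J^2=0$, so $J$ is a coherent $\OO_{Y'}$-module. By induction $X$ is a fibre in $Y'$. Hence $R=H^0(X,\OO_{Y'})$ is an analytic algebra and $M=H^1(X,J)$ is a finite $R$-module.

The connecting map $\partial:R\to M$ sends $u$ to the class of the cocycle $u_j-u_i$, where the $u_i$ are local lifts of $u$ to $Y$. Its kernel is the image of $H^0(X,\OO_Y)$. Since $J^2=0$, $\partial$ is a derivation. In particular it extends continuously to $\wh\partial:\wh R\to\wh M$.

Let $\bar f\in\wh R^m$ be the restriction of $f$. We claim that $\wh\partial\bar f=0$. Fix $l$. By the Artin--Rees lemma and the compactness of $X$, there is $k$ with $J\cap I^k\subset I^lJ$ near $X$. If $u\in R^m$ is close enough to $\bar f$, then it agrees with $\bar f$ modulo $I^k$. So it has local lifts $u_i$ which agree with $f$ modulo $I^k$. Then the components of $u_j-u_i$ lie in $J\cap I^k$, and $\partial u$ maps to zero in $H^1(X,J/I^lJ)^m$. By continuity, so does $\wh\partial\bar f$. As $l$ is arbitrary, Theorem \ref{grauert} proves the claim.

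Let $R'=R\oplus M$ be the analytic algebra in which $M^2=0$, and put $a(u)=(u,0)$, $b(u)=(u,\partial u)$. By the claim and Lemma \ref{defideal}, Lemma \ref{equalizer} applies to $\bar f$. It gives $g\in R^m$ with $\partial g=0$ which generates an ideal of definition. This $g$ lifts to $Y$, and the lift has zero set $X$ near $X$. \qed

\section{Variations; the proofs of Theorem \ref{global} and of the corollaries}

\subsection{\underline{Families of fibres}}
Let $p:A\to B$ extend formally. By a \textbf{local contraction} we mean a proper map $\varphi:U\to S$ from an open subset of $Y$ onto a Stein space, with $\varphi_*\OO_U=\OO_S$, such that each fibre of $\varphi$ which meets $A$ is a fibre of $p$. The fibres of such a map are the maximal compact connected analytic subsets of $U$.

\begin{lemma}\label{local}
Each fibre $X$ of $p$ has arbitrarily small neighbourhoods which carry a local contraction.
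\end{lemma}

\begin{proof}
Take $f$ and $h$ as in Definition \ref{def-extends}, and let $I_A\subset I$ be the ideals of $A$ and $X$. Near $X$, representatives of $f$ of high order generate an ideal containing $I_A^c$. Representatives of $h$ generate, together with $I_A$, an ideal containing a power of $I$. So $(f,h)$, viewed as formal functions along $X$, cut out $X$. By Theorem \ref{main}, $X$ is a fibre in $Y$. Let $\varphi:U\to S$ be the Stein factorization of a proper defining map, and put $R=H^0(X,\OO_Y)$. Since $X$ is connected, it is a fibre of $\varphi$.

Next, $Q=H^0(X,\OO_Y/I_A^{c+1})$ is a finite $R$-module. By Theorem \ref{grauert}, the class of $f_j$ in $Q$ lies in the image of $\wh R\to\wh Q$. As the cokernel of $R\to Q$ injects into its completion, this class lies in the image of $R$. So $f$ has a representative of order $c$ along $A$ which is holomorphic near $X$. It has zero set $A$ there, and it is constant on the fibres of $\varphi$. Hence, near $X$, the set $A$ is a union of fibres of $\varphi$.

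If such a fibre is close to $X$, then $p$ maps it into a Stein open subset of $B$, hence to a point. Conversely, a fibre of $p$ close to $X$ lies in $U$, hence in a fibre of $\varphi$. It remains to replace $S$ by a small Stein neighbourhood of $\varphi(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
For local contractions $\varphi_i:U_i\to S_i$ and $\varphi_j:U_j\to S_j$, let $U_{ij}$ be the union of their common fibres. It contains $A\cap U_i\cap U_j$. It is also open: near a common fibre, the fibres of each map lie in the domain of the other, so they coincide by maximality.

Since $A$ is closed and $p$ is proper, Lemma \ref{local} lets us choose local contractions $\varphi_i$ and sets $V_i\subset K_i\subset U_i$ with the following properties. Both $V_i$ and $K_i$ are unions of fibres of $\varphi_i$, the $V_i$ are open and cover $A$, and the $K_i$ are compact and form a locally finite family in $Y$. Let $Z_{ij}\subset K_i$ be the union of the fibres of $\varphi_i$ which meet $(K_i\cap K_j)\setminus U_{ij}$. It is compact and disjoint from $A$. So
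\[U=\bigcup_iV_i\setminus\bigcup_{i,j}Z_{ij}\]
is an open neighbourhood of $A$.

Let $y\in U\cap V_i$, and let $F$ be the fibre of $\varphi_i$ through $y$. If $F$ meets $K_j$, then $F$ is a fibre of $\varphi_j$, because $y\notin Z_{ij}$. So if $F$ met some $Z_{jl}$, it would be contained in it, which is impossible. Hence $F\subset U$, and the sets $F$ form a partition of $U$. Let $\varphi:U\to S$ be the quotient map, and put $\OO_S=\varphi_*\OO_U$. Over $\varphi(U\cap V_i)$ it is a restriction of $\varphi_i$. Each fibre is compact and has a basis of saturated neighbourhoods. So $S$ is a Hausdorff complex space and $\varphi$ is proper.
\end{proof}

\subsection{\underline{Semiample conormal sheaves}}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $V$ be a small Stein neighbourhood of $b\in B$, and put $A'=p^{-1}(V)$. By (b) and Cartan's Theorem B, $H^1(A',J^k/J^{k+1})=0$ for $k\geq1$. So all the maps
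\[H^0(A',\OO_Y/J^{k+1})\to H^0(A',\OO_Y/J^k),\qquad k\geq1,\]
are onto. Use this to lift to all orders the pull-backs of equations of $b$; call the result $h$. By (a), finitely many sections generate $J^d/J^{d+1}$ on $A'$ if $V$ is small. Lift them as well; call the result $f$. By Nakayama's lemma, representatives of $f$ modulo high powers of $J$ generate $J^d$. So $f$ cuts out $A'$. Thus $p$ extends formally, and Theorem \ref{global} applies.
\end{proof}

\subsection{\underline{Deformations}}
We prove a slightly more precise form of Corollary \ref{cor2}.

\begin{proposition}\label{deform}
Let $\YY\to T$ be flat, with fibre $Y$ over $0$. Let $X$ be a fibre in $Y$ with $H^1(X,\OO_Y)=0$. Then $X$ is a fibre in $\YY$, $H^1(X,\OO_\YY)=0$, and $H^0(X,\OO_\YY)\to H^0(X,\OO_Y)$ is onto.
\end{proposition}

\begin{proof}
Let $J\subset I$ be the ideals of $Y$ and $X$ in $\YY$. By flatness, each $J^k/J^{k+1}$ is a free $\OO_Y$-module of finite rank, so $H^1(X,J^k/J^{k+1})=0$ for $k\geq0$. Hence equations for $X$ in $Y$ lift to compatible elements of the rings $H^0(X,\OO_\YY/J^k)$. These are formal functions along $X$. Together with equations for $0\in T$, they cut out $X$. By Theorem \ref{main}, $X$ is a fibre in $\YY$.

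Let $F$ be $\OO_\YY$ or $J$. By Theorem \ref{grauert}, $H^1(X,F)$ injects into $\varprojlim H^1(X,F/I^kF)$. The map to the $k$-th term factors through $H^1(X,F/J^kF)$, which is zero. So $H^1(X,F)=0$, and the last two assertions follow.
\end{proof}

\subsection{\underline{Lagrangian flag manifolds}}
As in \cite{AV}, we rescale the neighbourhood to its linear model and trivialize the resulting family by Moser's argument. Proposition \ref{deform} supplies the cohomology vanishing that this requires.

\begin{proof}[Proof of Corollary \ref{cor3}]
Let $(Y,\Omega)$ be the ambient manifold, and let $\eps:\YY\to\C$ be its deformation to the normal bundle of $X$. The fibres are $Y$ for $\eps\neq0$ and $T^*X$ for $\eps=0$, and $\YY$ contains $X\times\C$. Darboux coordinates $(q,p)$ on $Y$ with $X=\{p=0\}$ give a chart $(q,p,\eps)$ on $\YY$, in which the map to $Y$ is $(q,\eps p)$. The fibrewise form $\omega=\eps^{-1}\Omega$ equals $\sum dp\wedge dq$ in these charts. So it extends over $\eps=0$, where it is the canonical form. We identify $X$ with $X\times\{0\}$.

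The vector fields on $X$, seen as fibrewise linear functions on $T^*X$, have zero set $X$. So $X$ is a fibre in $T^*X$. Moreover, $H^1(X,S^kT_X)=0$ for all $k\geq0$, since the structure sheaf of the algebraic variety $T^*X$ has no higher cohomology \cite{Bro}. By Theorem \ref{grauert}, $H^1(X,\OO_{T^*X})=0$. Proposition \ref{deform} now gives $H^1(X,\OO_\YY)=0$. Let $\mathcal J$ be the ideal of $X\times\C$. The map
\[H^0(X,\OO_\YY)\to H^0(X,\OO_{X\times\C})=\C\{\eps\}\]
is onto, so $H^1(X,\mathcal J)=0$.

In each chart, $v_i=\partial/\partial\eps$ preserves $\omega$ and is tangent to $X\times\C$. The difference $v_j-v_i$ is vertical, fibrewise symplectic and tangent to $X\times\C$. Near $X$, it is therefore the fibrewise Hamiltonian vector field $\xi(h_{ij})$ of a unique section $h_{ij}$ of $\mathcal J$. The $h_{ij}$ form a cocycle. After refining the cover, $h_{ij}=h_j-h_i$ with $h_i$ in $\mathcal J$. The fields $v_i-\xi(h_i)$ then glue to a holomorphic lift of $\partial/\partial\eps$ near $X$, which preserves $\omega$ and $X\times\C$.

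Its flow, for a small time $s>0$, maps a neighbourhood of $X$ in $T^*X$ symplectically to a neighbourhood of $X$ in $(Y,s^{-1}\Omega)$, and it maps $X$ onto $X$. We conclude by composing with a dilation of the fibres of $T^*X$ and with the cotangent lift of an automorphism of $X$.
\end{proof}

\subsection{\underline{An open problem}}
Between Theorem \ref{main} and Example \ref{ex-div} lies the case where there are many formal functions, but they do not cut out $X$. This happens, for instance, when $X$ is only a part of a fibre of a modification. Our argument does not apply there, since the Koszul complex is no longer exact away from $X$.

\medskip\noindent\textbf{Problem.} \emph{Let $X$ be a connected compact analytic subset of an $n$-dimensional complex manifold. Suppose that there are formal functions along $X$ with $df_1\wedge\dots\wedge df_n\neq0$. Can every formal function along $X$ be approximated to any finite order by holomorphic ones?}

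\end{document}
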